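# Eigenstates concentrate on unstable orbits only where the instability is undone

Claude

*Autonomous unpublished manuscript*

Bound eigenstates of smooth systems with two degrees of freedom, including smooth oval billiards, are studied in the semiclassical limit. It is proved that they cannot concentrate on an unstable periodic orbit, or on any other proper invariant set, unless that set is shadowed by orbit segments whose Lyapunov exponents tend to zero. For a hyperbolic set this requires returning trajectories which carry the unstable direction onto the stable one, as on a separatrix. The rest of phase space may be arbitrary.

Heller's pictures of eigenstates with excess density along unstable periodic orbits date from 1984 [1], and his explanation of these scars uses only the motion near the orbit. Davis [2] concluded from numerical work that neither the instability of an orbit nor the short time motion near it decides whether eigenstates localize there. He attributed the localization to separatrices, such as the one in the elliptical billiard.

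Rigorous work has divided into two kinds. In a general system the probability outside a neighborhood of a hyperbolic orbit is at least $c/|\log h|$ [3-4], and integrable examples attain this bound [3]. Complete concentration has been excluded under global hypotheses, by entropy bounds for Anosov geodesic flows and nonpositively curved surfaces [5-6]. The strongest result on supports is due to Dyatlov and Jin [7] and to Dyatlov, Jin and Nonnenmacher [8]: on a surface with Anosov geodesic flow, every limit of eigenstates has full support. The authors of [8] expected the same after adding a small potential. A recent review is [9]. None of these exclusions applies once there is an island of stability.

The purpose of this article is to remove the global hypothesis. The result contains the full support theorem of [8], proves the extension expected there, and turns the role of the separatrix in [2] into a necessary condition.

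Let $P=-h^2\Delta+V$ on a closed surface, with $V$ smooth. Let $p$ be the classical Hamiltonian and $\Phi^t$ its flow, with $\Phi=\Phi^1$. Assume that $\Sigma=\{p=E\}$ is connected and that $dp\ne0$ on it. All orbits below lie in a fixed thin energy shell about $\Sigma$. Put $T=|\log h|$, and consider normalized states $u=u_h$ with

$$\|(P-E_h)u\|\le \alpha h/T,\qquad E_h\to E,\quad h\to0. \tag{1}$$

Eigenstates satisfy (1) for every $\alpha$. A *semiclassical measure* $\mu$ is a weak limit of their Wigner functions, and is an invariant probability measure on $\Sigma$. A confining potential in the plane is covered by placing the classically allowed region in a torus.

Let $\Pi_y$ be the plane at $y$ which is tangent to the energy surface and orthogonal to the flow, normed so that the symplectic form $\omega$ is its area form. Let $A^n(y):\Pi_y\to\Pi_{\Phi^ny}$ be the stability matrix, which has determinant one. For a nonempty compact invariant set $K\subset\Sigma$, put $d(y)=\operatorname{dist}(y,K)$. Orbit segments $y_k,\Phi y_k,\dots,\Phi^{n_k}y_k$ *shadow* $K$ if $n_k\to\infty$ and the average of $d$ along them tends to zero. They may make excursions anywhere, provided these take a vanishing fraction of the time. Define

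$$\chi(K)=\inf\ \liminf_{k\to\infty}\frac1{n_k}\log\|A^{n_k}(y_k)\|,$$

with the infimum over all shadowing sequences.

**Theorem 1.** *If $K\neq\Sigma$ and $\chi(K)>0$, there is $\alpha>0$ such that $\mu(K)\le1-\alpha$ for every semiclassical measure of states satisfying (1). In particular, for every semiclassical measure of eigenstates, either $\chi(\operatorname{supp}\mu)=0$, or the flow on $\Sigma$ is Anosov and $\operatorname{supp}\mu=\Sigma$.*

If $K$ is hyperbolic, extend its unstable and stable directions $E^u,E^s$ continuously to a neighborhood. Say that $K$ has a *fold* if there are points $y_k$, integers $n_k\ge1$ and vectors $v_k$ such that: 1) $d(y_k)\to0$ and $d(\Phi^{n_k}y_k)\to0$, and 2) the angles between $v_k$ and $E^u$, and between $A^{n_k}(y_k)v_k$ and $E^s$, tend to zero. A separatrix or a homoclinic tangency gives a fold.

**Theorem 2.** *A hyperbolic set without a fold has $\chi(K)>0$. Hence eigenstates can concentrate on a hyperbolic periodic orbit, or on a hyperbolic set other than $\Sigma$, only if it has a fold.*

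An Anosov energy surface has an invariant cone field, which persists at nearby energies, so it has no fold. Its semiclassical measures therefore have full support, whatever the size of $V$. Billiards are treated in Theorem 3 below.

The proof of Theorem 1 has three parts: 1) the Husimi function of $u$ is the distribution of a stationary classical trajectory with jumps of size about $h^{1/2}$; 2) if $u$ concentrates on $K$, such trajectories form a porous set at scales just above $h^{1/2}$; and 3) the dynamics is linear at these scales, and the fractal uncertainty principle of Bourgain and Dyatlov [10] gives a contradiction.

The use of that principle, and the sorting of trajectories by their few excursions, come from [7-8]. Its use for linear observables follows the treatment of cat maps in [11]. Transport estimates like the one behind part 1 appear in [12]. The point of the present argument is that it never propagates a wavefunction beyond a small multiple of $T$, so the excursions need not be hyperbolic.

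Consider first the classical dynamics. Fix $0<\chi<\min(1,\chi(K))$. By definition there are $n_0$ and $\alpha_0>0$ such that

$$n\ge n_0,\quad \frac1{n+1}\sum_{j=0}^n d(\Phi^jy)\le\alpha_0\quad\Longrightarrow\quad\|A^n(y)\|\ge e^{\chi n}. \tag{2}$$

For matrices of determinant one, uniform exponential growth over a compact invariant set implies uniform hyperbolicity [13]. So $K$ is hyperbolic, which also gives the Anosov alternative in Theorem 1. Let $10\theta$ be a lower bound for the angle between $E^u$ and $E^s$. Choose $\Lambda\ge1$ so that the first and second derivatives of $\Phi^{\pm n}$ are at most $Ce^{\Lambda n}$.

Further parameters will be fixed in the order $L,\rho,(\eta,\alpha_1),\varepsilon,\delta,\kappa,\alpha$, and then $h\to0$. Constants $C,c$ depend neither on $h$ nor on parameters not yet fixed.

**Lemma 1.** *There is $L$, with $e^{\chi L/2}\ge4$, such that the following holds for all small $\alpha_1$. Suppose $n\ge L$, and the averages of $d$ over all initial and all final pieces of $y,\dots,\Phi^ny$ are at most $2\alpha_1$. Then $A^n(y)$ maps vectors within $2\theta$ of $E^u$ to vectors within $\theta/2$ of $E^u$, and stretches them by at least $2e^{\chi n/2}$. Its inverse does the same with $E^s$.*

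*Proof.* Let $s_k$ be the most contracted unit vector of $A^k(y)$. One step changes lengths by a bounded factor, so $|A^ks_{k+1}|\le C/\|A^k\|$. The angle between $s_k$ and $s_{k+1}$ is therefore at most $C\|A^k\|^{-2}$. By (2), $s_n$ is within $Ce^{-2\chi L}$ of $s_L$.

On $K$ the same estimate puts $s_L$ within $Ce^{-2\chi L}$ of $E^s$, and by continuity this remains true when $d(y)\le2\alpha_1$. So $s_n$ is within $\theta/4$ of $E^s$ if $L$ is large. The same argument for the inverse puts the image of the most expanded direction within $\theta/4$ of $E^u$. A matrix with these singular directions, determinant one and norm at least $e^{\chi n}$ has the stated properties for large $L$. ∎

Near each point $y$, slide the points of the same energy along the flow onto a small disc tangent to $\Pi_y$. This assigns to them a *transverse coordinate* $z\in\Pi_y$ and a time offset, both smooth in $y$.

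**Lemma 2.** *For $y\in K$, the part of $K$ in the disc at $y$ contains no nontrivial arc through $y$ whose chords are within $2\theta$ of $E^u(y)$. The same holds for $E^s$.*

*Proof.* The argument is a standard one for conservative systems (compare [14]). Near $y$, the points of such an arc lie on distinct local weak stable manifolds. By invariance of domain these fill an open subset of $\Sigma$, all of whose points approach $K$. Almost every point is recurrent, so $K$ has a nonempty interior $O$.

The stable and unstable manifolds of a recurrent point of $O$ lie in $O$, because $O$ is open and invariant. By continuity, $\overline O$ contains the local weak stable and unstable manifolds of all its points, and so contains a neighborhood of each of them. Thus $\overline O=\Sigma$, contrary to $K\ne\Sigma$. ∎

Now consider the quantum state. Put $r=h^{1/2-\delta}$, $U_1=e^{-iP/h}$ and $\Sigma_h=\{p=E_h\}$. A symbol *varies on scale $r$* if its derivatives of order $k$ are $O(r^{-k})$. For such symbols the product rule and Egorov's theorem for $U_1$ hold with errors $O(h/r^2)$ in norm. Up to $O(h^\infty)$, supports are intersected by products and moved by $\Phi$ under $U_1$ [8,15].

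**Lemma 3.** *There is a stationary random sequence $(y_j)_{j\in\mathbb Z}$ in $\Sigma_h$, whose one-point distribution $\nu$ tends to $\mu$, such that*

$$\operatorname{Prob}\{\operatorname{dist}(y_{j+1},\Phi y_j)>r\}\le C(h^{\delta/2}+\alpha/T).$$

*If $0\le a\le1$ varies on scale $r$ and equals one within distance $r$ of a compact set $X\subset\Sigma_h$, then $\|u-\operatorname{Op}(a)u\|^2\le1-\nu(X)+o(1)$.*

*Proof.* Let $\tilde\nu$ be the Husimi measure of $u$, defined in charts with a partition of unity. For symbols varying on the finer scale $r_0=h^{1/2-\delta/2}$,

$$\int a\,d\tilde\nu=\langle\operatorname{Op}(a)u,u\rangle+O(h^\delta).$$

Dividing by $p-E_h$ and using (1) shows that all but $O(h^\delta)$ of its mass is within $r_0$ of $\Sigma_h$. Let $\nu$ be its projection to $\Sigma_h$, with the exceptional mass placed anywhere. The last assertion follows by integrating $(1-a)^2$.

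Let $f$ be a function on $\Sigma_h$ with $|f|\le1$ and Lipschitz constant $1/r$. Extend it to the shell and smooth it on scale $r_0$, which changes it by $O(h^{\delta/2})$. By (1), $U_1u$ is within $\alpha/T$ of a phase times $u$. Egorov's theorem gives

$$\Big|\int f\circ\Phi\,d\nu-\int f\,d\nu\Big|\le C(h^{\delta/2}+\alpha/T).$$

Apply Kantorovich duality to the metric $\min(1,\operatorname{dist}/r)$. It gives a pair $(y,y')$, both distributed as $\nu$, for which the mean distance in this metric from $\Phi y$ to $y'$ obeys the same bound. Take the stationary Markov chain whose consecutive pairs have this law. ∎

Suppose, for a contradiction, that $\mu(K)>1-\alpha$. Put $N=\lceil2T/\chi\rceil$. For a sequence $(y_j)_{|j|\le N}$ in $\Sigma_h$, call a time $t$ *good* if the average of $d(y_j)$ over every window with $t$ as an endpoint is at most $\alpha_1$. Other times are *bad*. Call the sequence *admissible* if all its jumps are at most $r$, time $0$ is good, and at most $\kappa T$ times are bad. Let $X$ be the compact set of points $y_0$ of admissible sequences.

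For small $h$, $\int d\,d\nu\le C\alpha$. By the maximal ergodic inequality, each time is bad for the random sequence with probability at most $C\alpha/\alpha_1$. Markov's inequality bounds the number of bad times, and Lemma 3 bounds the jumps. So, whatever $\kappa$ is, a small enough $\alpha$ gives

$$\nu(X)\ge0.99. \tag{3}$$

Admissible sequences are now sorted into classes. Put $t_0=0$, and let $t_{i+1}$ be the first good time with $t_{i+1}\ge t_i+L$. Call these the *sample times*, and call the gap $g_i=t_{i+1}-t_i$ *long* if $g_i>L$. A long gap contains at least $g_i-L$ bad times, so the long gaps have total length at most $(L+1)\kappa T$. Put

$$\rho_i=\rho\,e^{-2\Lambda g_i}.$$

A *class* $w$ specifies the set of bad times and, for each long gap, a cell of diameter $\rho_i^2$ which contains $y_{t_i}$. The cell is taken from a fixed covering of $\Sigma_h$ by $O(\rho_i^{-6})$ cells. The class specifies the same data for negative times.

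There are $e^{O(\kappa|\log\kappa|)T}$ sets of bad times and $e^{O(\kappa T)}$ choices of cells. Hence there are at most $h^{-q(\kappa)}$ classes, where $q(\kappa)\to0$ as $\kappa\to0$. Let $X_w\subset X$ correspond to the class $w$.

A subset of the line is *$\eta$-porous* on a range of scales if every interval $I$ with length in that range contains an interval of length $\eta|I|$ which misses the set. Put

$$\delta=\chi\varepsilon/16,\qquad r'=h^{1/2-2\delta},\qquad R=h^{1/2-6\Lambda\varepsilon},\qquad \varepsilon\le1/(100\Lambda).$$

**Lemma 4.** *One can fix $\rho,\eta,\alpha_1$ so that the following holds when $\varepsilon$, then $\kappa$, and then $h$ are small. Suppose $y\in\Sigma_h$ and the ball $B(y,R)$ meets $X_w$. There is a unit vector $e^+\in\Pi_y$ within $2\theta$ of $E^s$ such that, in canonical coordinates near $y$, the set*

$$\{\omega(e^+,y'-y):y'\in X_w\cap B(y,R)\}$$

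*is $\eta$-porous on all scales at least $r'$. There is also such a vector $e^-$ within $2\theta$ of $E^u$.*

*Proof.* Only $e^+$ is considered, since $e^-$ is obtained by reversing time. Fix a reference sequence $(y_j)$ of the class with $y_0\in B(y,R)$. All gaps satisfy $e^{\Lambda g_i}\le h^{-C\kappa}$. For small $\kappa$, therefore, each sequence stays within $r_1=h^{1/2-3\delta/2}$ of a true orbit during each gap.

Lemma 1 applies to the true orbit from $y_{t_i}$ over time $g_i$. Let $A_i$ be its stability matrix, followed by an area preserving identification with $\Pi_{y_{t_{i+1}}}$ which is $O(r_1)$ from the identity. Push $E^u$ forward from the first sample time, and pull $E^s$ back from the last. This gives bases $e_i^u,e_i^s$, within $\theta$ of $E^u,E^s$, with $|e^u_i|=1$ and $\omega(e_i^u,e_i^s)=1$, in which

$$A_i=\operatorname{diag}(\lambda_i,1/\lambda_i),\qquad|\lambda_i|\ge e^{\chi g_i/2}\ge4.$$

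Put $J_i=\lambda_0\cdots\lambda_{i-1}$. For any sequence of the class, let $z_i=(x_i,\xi_i)$ be its transverse coordinate about $y_{t_i}$ in this basis, measured in the maximum norm.

Suppose two sequences have $|z_i|\le S_i$, with $e^{\Lambda g_i}S_i$ small. By Taylor's formula their difference $\Delta_i$ satisfies

$$|\Delta_{i+1}-A_i\Delta_i|\le Ce^{\Lambda g_i}S_i|\Delta_i|+Cr_1, \tag{4}$$

and their time offsets change by at most $Ce^{\Lambda g_i}S_i+Cr_1$.

Let $cr'\le\ell\le CR$, and consider the sequences of the class which start in $B(y,R)$ and have $|x_0|\le\ell$. Let $m$ be the first index with $\ell|J_m|\ge\rho_m$. It exists because $|J_i|\ge h^{-0.6}$ once $t_i\ge0.6N$. For $i<m$, the number $\ell|J_i|$ is at most both $\rho e^{-2\Lambda g_i}$ and $\rho4^{i-m+1}$. Taking the geometric mean gives

$$\sum_{i<m}e^{\Lambda g_i}\ell|J_i|\le2\rho. \tag{5}$$

Fix a constant $\theta'$ much smaller than $\theta$. The claim is that, for small $\rho$ and a large constant $C_1$, any two of these sequences satisfy

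$$\big|\Delta_i-(J_i\Delta x_0,\ \Delta\xi_0/J_i)\big|\le\theta'|J_i|D,\qquad D=|\Delta x_0|+C_1r_1, \tag{6}$$

for $i\le m$. Suppose this holds up to some $i<m$. Comparison with the reference sequence allows $S_k=C(\ell|J_k|+R/|J_k|)$ for $k\le i$. By (5), $\sum_k e^{\Lambda g_k}S_k\le C\rho$, so the time offsets stay small and (4) applies. Also $|\Delta_k|\le2|J_k|D+CR/|J_k|$. Summing (4), the left side of (6) at $i+1$, divided by $|J_{i+1}|$, is at most

$$C\sum_{k\le i}e^{\Lambda g_k}S_k\Big(D+\frac R{|J_k|^2}\Big)+Cr_1\le C\rho D+Ch^{-C\kappa}R^2+Cr_1\le\theta'D.$$

This proves (6).

Put $s=\ell|J_m|$ and $\zeta=x_0/\ell\in[-1,1]$. Then $\rho_m\le s\le C\rho$, and $|J_m|\ge h^{-1/3}$ for small $\kappa$. So (6) gives

$$|\Delta_m-s\,\Delta\zeta\,e_m^u|\le\theta's\,(|\Delta\zeta|+o(1)). \tag{7}$$

Suppose the values of $\zeta$ come within $C\eta$ of every point of $[-1,1]$. There are two cases.

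1) If gap $m$ is long, two sequences with $\Delta\zeta\ge1$ have $|\Delta_m|\ge\rho_m/2$. They lie in one cell of diameter $\rho_m^2$, which is impossible for small $\rho$. Fix such a $\rho$.

2) Otherwise $s$ lies in the fixed interval $[\rho e^{-2\Lambda L},C\rho]$, and all the points at time $t_m$ are within $\alpha_1$ of $K$. If configurations satisfying (7) existed with $\eta$, $\alpha_1$ and the $o(1)$ term arbitrarily small, a subsequence would converge to a Lipschitz arc in $K$ with chords within $2\theta$ of $E^u$. Lemma 2 forbids this. Fix $\eta$ and $\alpha_1$ small enough to exclude such configurations.

It remains to replace $x_0$ by a linear function which does not depend on the reference sequence. For a sequence starting at $y'$,

$$x_0=\omega(y'-y_0,e_0^s)+O(R^2),$$

since $\omega$ vanishes between the flow direction and the energy surface. There is $c_0>0$, depending only on $\Lambda$, such that the products $A_{i-1}\cdots A_0$ of two reference sequences differ by $O(h^{1/4})$ as long as $t_i\le c_0T$. Choose a sample time in $[c_0T/2,c_0T]$. The stable vector of the second sequence has a bounded image under the first product. Its unstable component in the first basis is therefore $O(1/|J_i|)=O(h^{\chi c_0/4})$.

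Let $e^+$ be the direction of any one of these stable vectors, moved to $\Pi_y$. If $6\Lambda\varepsilon\le\chi c_0/4$, then for every reference sequence $x_0$ is an affine function of $\omega(e^+,y'-y)$ up to $O(r)$, with slope bounded above and away from zero.

Finally, suppose an interval $I$ with $|I|\ge r'$ contained no gap of length $\eta|I|$. Then $|I|\le CR$. Choose the reference sequence with its value near the middle of $I$, and take $\ell=c|I|$. The values of $\zeta$ would be $C\eta$-dense, which has just been excluded. ∎

Theorem 1 can now be proved. The fractal uncertainty principle is used in the following form ([10], extended to unbounded sets in Proposition 2.10 of [8]). For each $\eta>0$ there are $C$ and $0<\beta\le1$ such that

$$\|1_{\Omega_1}(-i\tilde h\,\partial_x)\,1_{\Omega_2}(x)\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\le C\tilde h^\beta \tag{8}$$

whenever $0<\tilde h<1$ and $\Omega_1,\Omega_2$ are $\eta/2$-porous on scales $\tilde h$ to $1$.

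Take a partition of unity on scale $r$. Let $a$ be the sum of its members which meet the $r$-neighborhood of $X$, and write $a=\sum_wa_w$, with $a_w$ supported within $Cr$ of $X_w$. Put $n=\lceil\varepsilon T\rceil$ and $U=U_1^n$. By (1), (3) and Lemma 3,

$$\|\operatorname{Op}(a)\,U\operatorname{Op}(a)\|\ge1/2. \tag{9}$$

It will be shown that, for all classes $w,w'$,

$$\|\operatorname{Op}(a_{w'})\,U\operatorname{Op}(a_w)\|\le Ch^{\beta\chi\varepsilon/4}. \tag{10}$$

Choose $\kappa$ with $2q(\kappa)<\beta\chi\varepsilon/4$. Summing (10) over the classes then contradicts (9).

To prove (10), take a partition of unity $\psi_k$ on the scale $R_0=h^{1/2-4\Lambda\varepsilon}$, and put

$$G_k=\operatorname{Op}(a_w\psi_k),\qquad H_k=\operatorname{Op}(a_{w'})UG_k.$$

Apply the propagation of supports one step at a time. For $j\le n$ this gives $U_1^jG_k=\operatorname{Op}(b_{k,j})U_1^jG_k+O(h^\infty)$, where $b_{k,j}$ varies on scale $r$ and is supported within $Cre^{\Lambda j}$ of $\Phi^j(\operatorname{supp}\psi_k)$.

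Supports which are $R_0$ apart have images at least $cR_0e^{-\Lambda n}\gg re^{\Lambda n}$ apart. So for each $k$, both $H_kH_l^*$ and $H_k^*H_l$ are $O(h^\infty)$ for all but a bounded number of $l$. By the Cotlar–Stein lemma it suffices to bound each $H_k$.

Choose $y_0\in X_w$ near the support of $a_w\psi_k$, and put $y_*=\Phi^ny_0$. Each $b_{k,j}$ is supported within $o(R)$ of $\Phi^jy_0$. It may be assumed that $X_{w'}$ meets $B(y_*,R)$, since otherwise $H_k=O(h^\infty)$.

On these small balls the evolution is linear, as in the usual theory of wavepackets [16]. To see this, use charts along the orbit, and let $\mathcal M_j$ be the unitary quantization of the affine approximation to $\Phi$ at $\Phi^jy_0$. Then $\mathcal M_j^{-1}U_1$ is a Fourier integral operator whose canonical map is tangent to the identity at that point. It has a symbol $e^{iS/h}b$, where $S$ is constant up to terms of third order and $|b|=1+O(h)$ at the center.

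On a ball of radius $R$, this symbol differs from a constant phase by $O(R^3/h+R)$, and each derivative costs at most a factor $1/R$. The Calderón–Vaillancourt theorem gives the same bound for the operator. Summing over the $n$ steps,

$$UG_k=e^{i\varphi}\mathcal MG_k+O(h^{1/4}),\qquad\mathcal M=\mathcal M_{n-1}\cdots\mathcal M_0. \tag{11}$$

Take $e^-$ from Lemma 4 for $(w,y_0)$, and $e^+$ for $(w',y_*)$. Define the linear observables

$$f_-(y)=\omega(e^-,y-y_0),\qquad f_+(y)=\omega(e^+,y-y_*).$$

Let $\Omega_\pm$ be the $Cr$-neighborhoods of the two porous sets. Since $r\ll r'$, they are $\eta/2$-porous on all scales at least $r'$.

The Weyl quantization of a function of $f_\pm$ is the same function of the operator $\hat f_\pm$. Inserting smooth cutoffs on scale $r$ therefore shows that, up to $O(h^\infty)$, $1_{\Omega_-}(\hat f_-)$ can be placed to the left of $G_k$. Likewise $1_{\Omega_+}(\hat f_+)$ can be placed to the right of $\operatorname{Op}(a_{w'})\operatorname{Op}(b_{k,n})$. With (11),

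$$\|H_k\|\le C\|1_{\Omega_+}(\mathcal M^{-1}\hat f_+\mathcal M)\,1_{\Omega_-}(\hat f_-)\|+Ch^{1/4}. \tag{12}$$

The two observables in (12) are linear, with commutator $\pm i\sigma h$, where

$$\sigma=|\omega(A^n(y_0)e^-,e^+)|.$$

The orbit from $y_0$ to $y_*$ stays within $o(1)$ of the future of an admissible sequence in class $w$, and of the past of one in class $w'$. Time $0$ is good for both, so Lemma 1 applies and gives $\sigma\ge ch^{-\chi\varepsilon/2}$.

By the Stone–von Neumann theorem, the observables are unitarily equivalent to $x$ and $\pm i\sigma h\,\partial_x$, acting on one variable. Put

$$\tilde h=r'^2/(\sigma h)\le Ch^{\chi\varepsilon/2-4\delta}=Ch^{\chi\varepsilon/4},$$

and measure $x$ in units of $r'/\tilde h$. The norm in (12) takes the form (8), with the sets $\pm(r'/\sigma h)\Omega_+$ and $(\tilde h/r')\Omega_-$. Both are porous on all scales at least $\tilde h$. This proves (10) and Theorem 1. ∎

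Theorem 2 is purely classical. It is a form of the known connection between near tangencies and a drop in Lyapunov exponents [17].

*Proof of Theorem 2.* If there is no fold, there are a neighborhood $W$ of $K$ and a small angle $\theta_1$ with the following property. No return $A^n(y)$, with $y$ and $\Phi^ny$ in $W$, maps a vector within $\theta_1$ of $E^u$ to within $\theta_1$ of $E^s$.

If such a return has large norm, its most contracted direction is not within $3\theta_1/4$ of $E^u$. Otherwise the image of the unstable cone would cover all but a small set of directions. Hence every return multiplies the length of a vector within $\theta_1/2$ of $E^u$ by at least a fixed $c>0$.

By hyperbolicity, if $L_1$ is large and $y$ is close enough to $K$, then $A^{L_1}(y)$ maps every vector outside the stable cone to within $\theta_1/2$ of $E^u$. It also stretches it by at least $2/\min(c,1)$.

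Cut a shadowing segment of length $n$ into blocks of length $L_1$. All but $o(n)$ of them start this close to $K$. Each such block, together with the return leading to the next one, doubles the length of an unstable vector. The two ends of the segment cost only a factor $e^{o(n)}$. So $\chi(K)\ge(\log2)/L_1$. ∎

The same conclusions hold for billiards. Consider a planar table with smooth boundary of positive curvature. Let $\Phi$ be its bounce map on the open annulus of boundary points and tangential momenta $|p_t|<1$, and put $A^n=D\Phi^n$.

**Theorem 3.** *Let $K$ be a compact invariant subset of this annulus with $\chi(K)>0$, for example a hyperbolic set without a fold. There is $\alpha>0$ such that every semiclassical measure of Dirichlet eigenfunctions gives weight at most $1-\alpha$ to the trajectories of $K$.*

*Proof.* Three known facts replace the smooth flow.

1) On each side of $K$ there is a family of invariant circles of positive measure, which are level sets of a smooth action coordinate [18]. So all relevant orbits stay in a fixed compact annulus.

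2) The boundary function $h\,\partial_nu$, with $1/h$ the wavenumber, is bounded in $L^2$ and is invariant, up to sign, under a boundary integral operator. Away from grazing, that operator is a Fourier integral operator quantizing the bounce map, plus $O(h)$ [19]. Apply to $h\,\partial_nu$ an operator with symbol $(1-p_t^2)^{-1/4}$, cut off near grazing. The result $v$ satisfies $U_1v=v+O(h)$ microlocally on the compact annulus. Here $U_1$ quantizes $\Phi^{\pm1}$, and its principal symbol has modulus one there and at most one elsewhere.

3) The limiting Husimi measure of $v$ on the compact annulus is a constant times the flux measure of $\mu$ [20]. If the trajectories of $K$ have weight above $1-\alpha$, then after normalization $v$ has limiting weight $1-O(\alpha)$ on $K$.

By Fubini's theorem, one can choose a circle in each family whose $Cr$-neighborhood has Husimi mass $O(r)$. Let $\Sigma_h$ be the annulus between them, and let $\nu$ be the normalized restriction of the Husimi measure to it. Test functions on $\Sigma_h$ can be cut off in these neighborhoods at a cost $O(r)$. So Lemma 3 holds, with an extra $O(\alpha)$ in its last assertion.

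Lemmas 1, 2 and 4 hold with the time offsets omitted. Lemma 2 uses that the open annulus is connected and differs from $K$. All orbits involved in (9)-(12) stay within $o(1)$ of $\Sigma_h$. Hence $\operatorname{Op}(a)Uv=\operatorname{Op}(a)v+O(nh)$, which gives (9), and the proof of (10) is unchanged. The proof of Theorem 2 is also unchanged. ∎

A simple example shows that these results apply when phase space is mixed, and that the instability of an orbit is not what matters. It uses the focusing caps of [21]. Take a pair of pants of curvature $-1$ with geodesic boundary. To each boundary circle, or neck, attach smoothly a surface of revolution whose radius $f$ increases to the equator of a round hemisphere. The result is a sphere, and each cap contains an open set of invariant tori.

The condition $YY'\ge0$ on a Jacobi field $Y$ is preserved in the pair of pants, and also across a hemisphere, where $(Y,Y')$ changes sign. Between a neck and its equator, a crossing geodesic of angular momentum $j$ has the positive Jacobi field $Y_0=(f^2-j^2)^{1/2}$, with $Y_0'=0$ at both ends. The ratio $Y/Y_0$ is monotone, so the condition is preserved there too.

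The unstable and stable directions in the pair of pants are $Y'=Y$ and $Y'=-Y$. No compact invariant set in its interior has a fold, so none can carry all the weight of states satisfying (1) with small $\alpha$.

The necks have exactly the same Lyapunov exponent as the interior closed geodesics. But each bounds a separatrix, and the tori just inside it spend almost all their time near the neck. Their WKB states, which have error $O(h^\infty)$, concentrate completely on the neck as the tori approach the separatrix. Two orbits of one system, equally unstable, thus behave in opposite ways.

How far do these results go? The order $h/T$ in (1) cannot be enlarged, because states with error $Ch/T$ concentrate on any hyperbolic closed orbit [22]. The constant $\alpha$ is not explicit. Partial scars, like those of cat maps [23], are not excluded, and neither are enhancements whose weight vanishes as $h\to0$.

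The stadium and other tables whose curvature jumps are not covered, and $\chi(K)>0$ has not been verified here for any particular smooth oval. Nor is it claimed that every fold produces localized eigenstates. What has been proved is the necessary condition: in every system considered here, eigenstates can concentrate on an unstable periodic orbit only if returning trajectories cancel its instability.

[1] E. J. Heller, Phys. Rev. Lett. **53**, 1515 (1984).

[2] M. J. Davis, "Difficulties with the scars model of quantum localization", arXiv:chao-dyn/9607013.

[3] Y. Colin de Verdière and B. Parisse, Comm. Partial Differential Equations **19**, 1535 (1994).

[4] N. Burq and M. Zworski, J. Amer. Math. Soc. **17**, 443 (2004); H. Christianson, J. Funct. Anal. **246**, 145 (2007).

[5] N. Anantharaman, Ann. of Math. **168**, 435 (2008); N. Anantharaman and S. Nonnenmacher, Ann. Inst. Fourier **57**, 2465 (2007).

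[6] G. Rivière, Duke Math. J. **155**, 271 (2010); Ann. Henri Poincaré **11**, 1085 (2010).

[7] S. Dyatlov and L. Jin, Acta Math. **220**, 297 (2018).

[8] S. Dyatlov, L. Jin and S. Nonnenmacher, J. Amer. Math. Soc. **35**, 361 (2022).

[9] S. Nonnenmacher, arXiv:2606.12098.

[10] J. Bourgain and S. Dyatlov, Ann. of Math. **187**, 825 (2018).

[11] S. Dyatlov and M. Jézéquel, arXiv:2108.10463.

[12] F. Golse and T. Paul, Arch. Ration. Mech. Anal. **223**, 57 (2017); J. Cotler and F. Hernández, arXiv:2509.07185.

[13] J.-C. Yoccoz, in *Modern Dynamical Systems and Applications* (Cambridge, 2004); J. Bochi and N. Gourmelon, Math. Z. **263**, 221 (2009).

[14] J. Bochi and M. Viana, in *Modern Dynamical Systems and Applications* (Cambridge, 2004).

[15] M. Zworski, *Semiclassical Analysis* (AMS, 2012).

[16] K. Hepp, Comm. Math. Phys. **35**, 265 (1974); M. Combescure and D. Robert, Asymptot. Anal. **14**, 377 (1997).

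[17] J. Buzzi, S. Crovisier and O. Sarig, Invent. Math. **230**, 767 (2022).

[18] V. F. Lazutkin, *KAM Theory and Semiclassical Approximations to Eigenfunctions* (Springer, 1993).

[19] A. Hassell and S. Zelditch, Comm. Math. Phys. **248**, 119 (2004).

[20] P. Gérard and É. Leichtnam, Duke Math. J. **71**, 559 (1993).

[21] V. J. Donnay, Ergodic Theory Dynam. Systems **8**, 531 (1988); K. Burns and M. Gerber, ibid. **9**, 27 (1989).

[22] S. Eswarathasan and S. Nonnenmacher, Ann. Inst. Fourier **67**, 2307 (2017).

[23] F. Faure, S. Nonnenmacher and S. De Bièvre, Comm. Math. Phys. **239**, 449 (2003).
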